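\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\MI}{\operatorname{I}}

\title{An Elekes--R\'onyai Dichotomy for Smoothing\\ by Arbitrary Frostman Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F(\cdot,y)$ be a real-analytic one-parameter family of maps of
$\R^d$ with Jacobian not identically zero. We prove that either some
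scalar function of $F$ has the form $h_1(x)+h_2(y)$, or averaging over
$y$ against any Frostman measure gains $\eps$ derivatives in $L^2$,
away from an analytic hypersurface. The gain depends only on $d$ and
the Frostman exponent, which may be arbitrarily small. In the second
case $F(A\times B)$ has positive Lebesgue measure whenever
$\dim B\ge\beta>0$ and $\dim A>d-\eps(d,\beta)$, and the entropy
deficit of $F(X,Y)$ is smaller than that of $X$ by a fixed factor, up
to a mutual information penalty. For $d=1$, the earlier
positive-measure theorems required $\dim B>1/2$. The proof uses
collisions between long compositions to create branching at scales
where the measure itself has none.
\end{abstract}

\tableofcontents

\section{Introduction, definitions, and main results}

\subsection{Background and motivation}

Elekes and R\'onyai \cite{ER} showed that a bivariate polynomial expands
finite Cartesian products unless it comes from addition or
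multiplication. Two methods carry this principle over to fractal sets.
The first uses discretized incidence geometry. It gave Raz and Zahl
\cite{RZ} a dimension gain for every non-special analytic $f$ and all
sets of a common dimension $\alpha\in(0,1)$. The exponent $4\alpha/3$,
for $\alpha\le2/3$, was later obtained by Demeter and O'Regan \cite{DO}
for $x(x+y)$, and by Li, Pham, Pham and Shen \cite{LPPS} in general.

The second method uses Sobolev estimates for Fourier integral
operators. Its conclusions are stronger, but it needs large
dimensions. Pham \cite{Pham} proved that $f(A\times B)$ has positive
measure when $\dim A+\dim B>5/3$, and the threshold was lowered to
$3/2$ in \cite{LPPS}. Both results need $\dim B>1/2$, even if
$\dim A=1$.

Iosevich, Pham, Quan, Senger and Xue \cite{IPQSX} developed both
methods for the entropies of Frostman random variables. Their
qualitative theorem covers equal exponents. For unequal exponents they
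use a Sobolev estimate, and assume $s_1+s_2>4/3$. We ask whether
Sobolev smoothing needs any dimensional threshold at all, and show that
it does not. The only obstruction is the Elekes--R\'onyai special form,
and this remains true in every dimension.

Two neighboring theories should be mentioned. For averages against
smooth measures, smoothing under a bracket condition is due to Christ,
Nagel, Stein and Wainger \cite{CNSW}. For singular measures on Lie
groups, it is approached through product theorems and flattening; see
Bourgain--Gamburd \cite{BG}, de Saxc\'e \cite{dS},
Boutonnet--Ioana--Salehi Golsefidy \cite{BISG}, and He--de Saxc\'e
\cite{HS}, where the role of the derived algebra is identified. Cheong,
Pham and Shen \cite{CPS} treat similarities when the parameter measure
has large dimension. The maps considered here usually generate an
infinite-dimensional pseudogroup, and we use no product theorem. On the
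discrete side, very unbalanced products were studied by Bays and Zou
\cite{BZ}.

\subsection{Definitions and main results}

Logarithms are to base two, $e(t)=e^{2\pi it}$, and $\dim$ is Hausdorff
dimension. A measure $\nu$ on $\R$ is $(\beta,C)$-Frostman if
$\nu(J)\le C|J|^\beta$ for every interval $J$. We always take
$0<\beta<1$.

Let $\Omega\subset\R^d$ be a connected open set and $I$ an open
interval. Let $F:\Omega\times I\to\R^d$ be real analytic, with
$\det D_xF\not\equiv0$. Where the determinant is nonzero, put
\[
 \varphi_y=F(\cdot,y),\qquad
 V_y=(D\varphi_y)^{-1}\partial_y\varphi_y .
\]
Thus $V_y$ is a vector field in $x$.

\begin{definition}
The map $F$ is \emph{special} if, on some nonempty open box,
\begin{equation}\label{eq:special}
 h(F(x,y))=h_1(x)+h_2(y)
\end{equation}
for analytic scalar functions $h,h_1,h_2$ with $\nabla h_1\ne0$.

At a point $(x_0,y_0)$ with $\det D_xF\ne0$, let $\g$ be the Lie
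algebra generated by the fields $V^{(a)}=\partial_y^aV_y|_{y=y_0}$,
$a\ge0$. The point is \emph{nondegenerate} if the values at $x_0$ of
the fields in $[\g,\g]$ span $\R^d$.
\end{definition}

For $d=1$, \eqref{eq:special} is the usual analytic special form. For
$a\in C_c^\infty(\Omega\times I)$ define
\[
 T_{a,\nu}g(x)=\int a(x,y)\,g(F(x,y))\,d\nu(y).
\]

\begin{theorem}[Smoothing]\label{thm:smooth}
Suppose that every point of $\operatorname{supp}a$ is nondegenerate.
For every $\beta$ there is $\eps>0$ such that, for all $s\in\R$ and all
$(\beta,C)$-Frostman measures $\nu$,
\begin{equation}\label{eq:smooth}
 \|T_{a,\nu}g\|_{H^{s+\eps}(\R^d)}
 \lesssim_{F,a,\beta,s}C\,\|g\|_{H^s(\R^d)}.
\end{equation}
\end{theorem}

\begin{theorem}[Dichotomy]\label{thm:dich}
For all $d$ and $\beta$ there is $\eps(d,\beta)>0$ with the following
properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $F$ is not special, there is an analytic function
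$R\not\equiv0$ on $\Omega\times I$, depending on $F$ and $\beta$, such
that \eqref{eq:smooth} holds with $\eps=\eps(d,\beta)$ for every $a$
supported in $\{R\ne0\}$. If $F$ is polynomial, so is $R$.
\item If $F$ is special, there are $a$ and a $\beta$-Frostman measure
$\nu$ such that $T_{a,\nu}$ is not bounded from $L^2$ to $H^\eps$ for
any $\eps>0$.
\end{enumerate}
\end{theorem}

Only the upper Frostman bound is assumed. The measure may therefore
look purely atomic over long ranges of scales. This case cannot be
avoided in statements about Hausdorff dimension, and it is the main
difficulty of the proof.

\begin{theorem}[Images of sets]\label{thm:sets}
For all $d$ and $\beta$ there is $\eps>0$ such that the following
holds. Let $F$ be non-special, and let $A\subset\Omega$ and
$B\subset I$ be Borel sets with $\dim A>d-1$ and $\dim B\ge\beta$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\dim F(A\times B)\ge\min\{d,\dim A+\eps\}$.
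\item If $\dim A>d-\eps$, then $F(A\times B)$ has positive Lebesgue
measure.
\item Suppose $\Omega=\R^d$, and put $A_0=A$ and
$A_{j+1}=F(A_j\times B)$. Then $A_j$ contains a ball for every
$j\ge(d+1)/\eps$.
\end{enumerate}
\end{theorem}

As in \cite{IPQSX}, $H_n(X)$ is the Shannon entropy of the dyadic cell
of side $2^{-n}$ containing $X$, and $\MI_n(X;Y)$ is the mutual
information of the cells of $X$ and $Y$. A real pair $(X,Y)$ is
conditionally $(s_1,s_2)$-Frostman if the law of $X$ given $Y$ is
$s_1$-Frostman and the law of $Y$ given $X$ is $s_2$-Frostman, with
uniform constants.

\begin{theorem}[Entropy]\label{thm:entropy}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $F$ be non-special, and let $K\times J$ be a compact box in
$\{R\ne0\}$. Let $(X,Y)$ be any random pair in $K\times J$ such that
the law of $Y$ is $(\beta,C)$-Frostman, $C\ge1$. Then, with
$c=c(d,\beta)>0$,
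\[
 H_n(F(X,Y))+2\MI_n(X;Y)\ge
 H_n(X)+c\bigl(dn-H_n(X)\bigr)-O(1+\log C).
\]
\item Let $f\in\R[x,y]$, and suppose that $G(S,y)=f(S-y,y)$ depends on
$S$ and is not special. Let $0<s_1,s_2<1$. Then every bounded,
conditionally $(s_1,s_2)$-Frostman pair satisfies
\[
 \max\{H_n(X+Y),H_n(f(X,Y))\}\ge\bigl(s_1+c'(1-s_1)\bigr)n-O(1),
\]
where $c'>0$ depends only on $s_2$.
\end{enumerate}
\end{theorem}

Part (i) makes no regularity assumption on $X$. Part (ii) gives a gain
above $s_1$ however small $s_2$ is. Our gains are not explicit, and
they do not improve the numerical bounds of \cite{DO,LPPS} for sets of
equal dimension.

\subsection{Examples covered by the general theorem}

For $d=1$ and $F=f$ we have $V=f_y/f_x$ and
\[
 [V,\partial_yV]=V^2\,\partial_x\partial_y\ln|V|.
\]
So a point is nondegenerate whenever $f_x$, $f_y$ and the Blaschke
curvature of the web $(x,y,f)$ are nonzero there. This covers $x(x+y)$,
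$xy(x+y)$ and $(x+y)^2+x-y$. For $f=xy$, the map $G=(S-y)y$ has
$[V,\partial_yV]=2/y^2$. Hence Theorem~\ref{thm:entropy}(ii) contains
an unbalanced sum--product estimate for dependent variables.

\subsection{Overview of the proofs}

By positivity, it suffices to bound a high power of $T^*T$ at frequency
$\lambda$. This power is an average over long compositions, which we
call words. Suppose the words can be grouped into classes whose members
differ by a displacement somewhat larger than $1/\lambda$. Then each
class acts locally as a Fourier multiplier. Conjugating by further
letters makes the phase of the multiplier multilinear, and Bourgain's
theorem on multiplicative convolutions gives cancellation. Such a use
of that theorem goes back to Bourgain and Dyatlov \cite{BD}.

The Frostman condition does not provide these classes, since $\nu$ need
not branch near the scale $1/\lambda$. It provides branching only at
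some much coarser scale $2^{-\tau}$. We propagate it from $2^{-r}$ to
$2^{-r-\tau}$ as follows. Concatenate many blocks that branch at scale
$2^{-r}$, separated by free letters. By pigeonholing, many pairs of
such words have jets agreeing to within $2^{-r-\tau}$. Moving a free
letter common to both words by $2^{-\tau}$ preserves this agreement.
But it changes their difference by a Lie bracket of size about
$2^{-r-\tau}$, so the agreement is usually no better.

Using commutators to reach finer scales is a familiar idea from Lie
groups; see \cite{BG}. Here the commutator appears as a derivative of a
collision, so the words need not form an approximate group.

\section{The sum--product input and the algebra of the family}

\subsection{Multiplicative convolutions}

We use one deep result. It is due in its original form to Bourgain
\cite{B}. The version below follows from
\cite[Theorem~1.5]{OSS}, with all energy exponents equal to $\beta/3$.

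\begin{proposition}\label{prop:B}
Let $k>3/\beta$. There is $\eta_0\in(0,1)$ such that the following
holds for all sufficiently large $|\omega|$. If probability measures
$\mu_1,\dots,\mu_k$ on $[-1,1]$ satisfy
$\mu_i(J)\le|\omega|^{\eta_0}|J|^{\beta/2}$ for all intervals with
$|J|\ge|\omega|^{-1}$, then
\[
 \Bigl|\int e(\omega t_1\cdots t_k)\,d\mu_1\cdots d\mu_k\Bigr|
 \le|\omega|^{-\eta_0}.
\]
\end{proposition}

\subsection{Special factors}

\begin{lemma}\label{lem:special}
If $F$ is not special, it has a nondegenerate point.
\end{lemma}

\begin{proof}
Suppose there is none. Fix $(x_0,y_0)$ with $\det D_xF\neq0$. Move
$x_0$ so that the distributions spanned by $\g$ and $[\g,\g]$ have
constant rank near it. The second distribution has rank less than $d$
and is preserved by brackets with $\g$. It is therefore integrable, and
$\g$ projects to commuting vector fields on the local leaf space.

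If the projected fields do not span, let $h_1$ be a common first
integral with nonzero gradient. If they span, choose coordinates that
rectify a frame of them. All the projected fields are then constant,
and we let $h_1$ be a coordinate. In both cases $V^{(a)}h_1$ is
constant for every $a$. By analyticity, $V_yh_1=h_2'(y)$ for a function
$h_2$ with $h_2(y_0)=0$. Consequently
\[
 \partial_y\,h_1(\varphi_y^{-1}(z))=-h_2'(y),
\]
and \eqref{eq:special} holds with $h=h_1\circ\varphi_{y_0}^{-1}$.
\end{proof}

\subsection{Jets and words}

From now until the end of the proof of Theorem~\ref{thm:smooth}, fix a
nondegenerate point $(x_0,y_0)$. Composing with $\varphi_{y_0}^{-1}$,
which does not change $V_y$, we may assume
$\varphi_{y_0}=\mathrm{id}$. Write
$\Phi^*W=(D\Phi)^{-1}\,W\circ\Phi$ for the pullback of a vector field.
Put $\g_1=\g$ and $\g_{N+1}=[\g,\g_N]$. Let $j_x^m$ denote the
$m$-jet at $x$, and set
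\[
 E_m^N(x)=\{j_x^mW:W\in\g_N\}.
\]

\begin{lemma}\label{lem:jets}
For every $N$, the values of $\g_N$ at $x_0$ span $\R^d$. For $(x,y)$
near $(x_0,y_0)$, the dimension of $E_m^N(x)$ is constant,
$j_x^mV_y\in E_m^1(x)$, and
$\varphi_y^*E_m^N(\varphi_y(x))=E_m^N(x)$.
\end{lemma}

\begin{proof}
Let $\mathfrak h$ be the subalgebra of fields in $\g$ that vanish at
$x_0$. Nondegeneracy gives $\g=\mathfrak h+\g_2$. If
$\g=\mathfrak h+\g_N$, then
$\g_2\subset\mathfrak h+\g_{N+1}$, so $\g=\mathfrak h+\g_{N+1}$. This
proves the first assertion.

For $U\in\g$ and $W\in\g_N$, the analytic function
$t\mapsto j_x^m(\exp(tU)^*W)$ has all its Taylor coefficients in
$E_m^N(x)$. So the flows of $\g$ preserve these spaces. Compositions
of the flows carry $x_0$ to every nearby point, and hence the dimension
is constant. The last two assertions follow from Taylor expansion in
$y$ at $y_0$, using
\begin{equation}\label{eq:pull}
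 \partial_y\varphi_y^*W=[V_y,\varphi_y^*W].\qedhere
\end{equation}
\end{proof}

If $\zeta$ is a linear functional on $m$-jets at $x$, we write
$\langle\zeta,W\rangle$ for its value on $j_x^mW$. We write
$\|\zeta\|_N$ for the norm of its restriction to $E_m^N(x)$. We also
regard $\zeta$ as a functional on jets of higher order.

A \emph{letter} is a map $\psi_i=\varphi_{y_i'}^{-1}\circ\varphi_{y_i}$.
The parameters $y_i'$ will be fixed, and all estimates will be uniform
in them. A \emph{word} $w=(y_1,\dots,y_\ell)$ defines the map
$\Phi_w=\psi_\ell\circ\dots\circ\psi_1$ and the fields
\[
 Z_i=(\psi_{i-1}\circ\dots\circ\psi_1)^*V_{y_i}.
\]
The chain rule and \eqref{eq:pull} give
\begin{equation}\label{eq:deriv}
 \partial_{y_i}\Phi_w=D\Phi_w\,Z_i,\qquad
 \partial_{y_i}\Phi_w^*W=[Z_i,\Phi_w^*W].
\end{equation}
By Lemma~\ref{lem:jets}, $j_x^mZ_i\in E_m^1(x)$. Also,
$\zeta\mapsto\zeta\circ\Phi_w^*$ changes $|\zeta|$ and $\|\zeta\|_N$ by
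bounded factors when the word has bounded length. The
\emph{difference field} of two words is
\[
 P_{w,\tilde w}=(D\Phi_w)^{-1}(\Phi_{\tilde w}-\Phi_w).
\]

Give the bracket $[V^{(a_1)},[V^{(a_2)},\dots,V^{(a_l)}]\dots]$ the
weight $\sum_i(a_i+1)$. Let $p(m)$ be the least integer such that the
$m$-jets at $x_0$ of the brackets of weight at most $p(m)$ span
$E_m^1(x_0)$.

\section{Localization preliminaries}

\subsection{Parameters and branching scales}

For $y$ near $y_0$, extend $\varphi_y$ from a neighborhood of $x_0$ to
a smooth family of diffeomorphisms of $\R^d$, equal to the identity
outside a compact set. Let
\[
 U_\Phi g=|\det D\Phi^{-1}|^{1/2}\,g\circ\Phi^{-1}.
\]
These operators are unitary, and $U_\Phi U_\Psi=U_{\Phi\circ\Psi}$. Fix
\begin{gather*}
 k=\lfloor3/\beta\rfloor+1,\qquad
 \theta_1=\frac{\beta}{100(k+1)},\qquad
 \theta_2=\frac{\beta\theta_1}{50},\qquad
 N_0=\lceil1/\theta_2\rceil,\\
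 m_N=k+(N_0+1-N)(N_0+4)\qquad(1\le N\le N_0).
\end{gather*}
Let $D$ be the dimension of the space of $m_1$-jets of maps
$\R^d\to\R^d$, and put $p=p(m_1)$. We shall prove the following
estimate.

\begin{proposition}\label{prop:main}
There are $\eps_0=\eps_0(d,\beta,p)>0$ and neighborhoods $\Omega_0$ of
$x_0$ and $I_0$ of $y_0$ with the following property. Let
$\chi\in C_c^\infty(\Omega_0)$, and let $\nu$ be a
$(\beta,1)$-Frostman measure on $I_0$. Let $\lambda=2^\Lambda$ with
$\Lambda\in\mathbb N$, and let $\widehat g$ be supported in
$\lambda/2\le|\xi|\le2\lambda$. Then
\[
 \Bigl\|\int U_{\varphi_y}(\chi g)\,d\nu(y)\Bigr\|_2
 \lesssim\lambda^{-\eps_0}\|\chi\|_{C^{100d}}\|g\|_2 .
\]
\end{proposition}

The remaining constants are chosen in this order.
Lemma~\ref{lem:span} below provides $A$ and $q$, depending only on
$d,\beta,p$. Put $A_N=N(A+20/\beta)$, and choose $\kappa>0$ with
\begin{equation}\label{eq:kappa}
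 (A_{N_0}+kA+2)\kappa\le\theta_2/20,\qquad
 \kappa\le2^{-k-4}\eta_0\theta_1 .
\end{equation}
Next come the word lengths. They depend on $\kappa$, but are bounded in
terms of $d,\beta,p$. Then we take $\Omega_0$ and $I_0$, with
$|I_0|\le1$, so small that all trajectories of such words stay where
the local statements apply. Finally $\lambda$ is large. Implicit
constants may depend on all the earlier choices.

Moving each $y$ to the left endpoint of its dyadic interval of length
$\lambda^{-2}$ changes the left side of Proposition~\ref{prop:main} by
$O(\lambda^{-1}\|\chi\|_{C^1}\|g\|_2)$. We may thus assume that $\nu$
is finitely supported and that $\nu(Q)\le|Q|^\beta$ for dyadic
intervals with $|Q|\ge\lambda^{-2}$.

\begin{lemma}[Branching scales]\label{lem:scales}
Up to a measure of mass $O(\Lambda^2\lambda^{-\kappa})$, the measure
$\nu$ is a combination, with coefficients at most one, of at most
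$\Lambda^2$ probability measures $\nu'\le\lambda^\kappa\nu$. For each
of these there are integers
\[
 \theta_1\Lambda\le\sigma\le5\theta_1\Lambda/\beta,\qquad
 \theta_2\Lambda\le\tau\le5\theta_2\Lambda/\beta
\]
with the following property. For $t\in\{\sigma,\tau\}$, all dyadic
intervals $Q$ of length $2^{-t}$, apart from a family of $\nu'$-mass at
most $\lambda^{-\kappa}$, satisfy
\begin{equation}\label{eq:regular}
 \nu'(J)\lesssim\lambda^{2\kappa}(|J|/|Q|)^{\beta/2}\,\nu'(Q)
 \qquad(J\subset Q,\ |J|\ge\lambda^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
Let $Q_t(y)$ be the dyadic interval of length $2^{-t}$ containing $y$.
For $\theta\in\{\theta_1,\theta_2\}$ put
$t_0=\lceil\theta\Lambda\rceil$. Discard the points with
$\nu(Q_{t_0}(y))<2^{-2t_0}$; their mass is $O(2^{-t_0})$. For every
other point, choose an integer $t\in[t_0,\Lambda]$ maximizing
$2^{\beta t/2}\nu(Q_t(y))$. The Frostman bound gives
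$2^{-\beta t/2}\ge2^{-2t_0}$, so $t\le4t_0/\beta$. By maximality,
\[
 \nu(Q_{t+j}(y))\le2^{-\beta j/2}\nu(Q_t(y))
 \qquad(0\le j\le\Lambda-t).
\]
Group the points according to the two resulting values $(\sigma,\tau)$.
Discard the classes of mass less than $\lambda^{-\kappa}$, and let
$\nu'$ be the normalized restriction of $\nu$ to a remaining class $E$.
Then \eqref{eq:regular} holds whenever
$\nu(E\cap Q)\ge\lambda^{-2\kappa}\nu(Q)$. The other intervals have
total $\nu'$-mass at most $\lambda^{-\kappa}$.
\end{proof}

It suffices to prove Proposition~\ref{prop:main} for one such $\nu'$.
From now on, random words have independent coordinates with law $\nu'$.
We call an interval \emph{regular} if it satisfies \eqref{eq:regular}.
Note that
\begin{equation}\label{eq:scales}
 \tau\le\sigma/10,\qquad(k+1)\sigma\le\Lambda/20 .
\end{equation}

\subsection{Spanning blocks}

\begin{lemma}[Sublevel sets]\label{lem:sub}
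Let $G$ be a smooth function on $I_0^i$ with bounded $C^{p+2}$ norm.
Suppose some fixed partial derivative of $G$ of order at most $p$ has
modulus $\gtrsim1$ everywhere. Then
$\nu^{\otimes i}\{|G|\le\eta\}\lesssim\eta^{c_1}$ for
$\lambda^{-1}\le\eta\le1$, where $c_1=(\beta/4)^p$.
\end{lemma}

\begin{proof}
We induct on the order of the derivative, the case of order zero being
trivial. Let $y_j$ be a variable occurring in the derivative, and put
$\eta'=\eta^{\beta/4}$. The inductive hypothesis, applied to
$\partial_jG$, bounds the measure of $\{|\partial_jG|\le\eta'\}$.

For the remaining set, fix the other variables and divide the
$y_j$-axis into intervals whose length is a small multiple of $\eta'$.
On an interval that meets $\{|\partial_jG|>\eta'\}$, the set
$\{|G|\le\eta\}$ is an interval of length $O(\eta/\eta')$. These
intervals contribute
$O((\eta')^{-1}(\eta/\eta')^\beta)=O(\eta^{\beta/2})$.
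\end{proof}

\begin{lemma}[Spanning]\label{lem:span}
There are $A$ and $q$, depending only on $d,\beta,p$, such that the
following holds for every $x$ near $x_0$. With probability
$1-O(\lambda^{-\kappa})$, a random word of length $q$ satisfies
\begin{equation}\label{eq:span}
 \max_{i\le q}|\langle\zeta,Z_i\rangle|
 \gtrsim\lambda^{-A\kappa}\|\zeta\|_1
\end{equation}
for all functionals $\zeta$ on $m_1$-jets at $x$.
\end{lemma}

\begin{proof}
First fix $\zeta$ with $\|\zeta\|_1=1$, and put
$G_i=\langle\zeta,Z_i\rangle$. Suppose that $x=x_0$ and that all
$y_j'=y_0$. The derivatives of $G_i$ at $(y_0,\dots,y_0)$ are
\[
 \langle\zeta,\mathcal D_{a_1}\cdots\mathcal D_{a_{i-1}}
 V^{(a_i)}\rangle,\qquad
 \mathcal D_a=\partial_y^a\varphi_y^*\big|_{y=y_0}.
\]
By \eqref{eq:pull},
$\mathcal D_{a+1}=\sum_{j\le a}\binom aj\ad(V^{(j)})\mathcal D_{a-j}$.
By induction, $\ad(V^{(a)})$ is therefore a noncommutative polynomial
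in the $\mathcal D_j$, homogeneous of weight $a+1$ when $\mathcal D_j$
has weight $j$. It follows that some $G_i$ with $i\le p$ has a
derivative of order at most $p$ whose modulus is $\gtrsim1$. By
continuity and the constant rank in Lemma~\ref{lem:jets}, this remains
true on a neighborhood, uniformly in $\zeta$.

Put $A'=(p+1)/c_1$. Since $\nu'\le\lambda^\kappa\nu$,
Lemma~\ref{lem:sub} gives
\[
 \PP\Bigl(\max_{i\le p}|G_i|\le\lambda^{-A'\kappa}\Bigr)
 \lesssim\lambda^{-\kappa}.
\]

Now take $q=pD$ and expose the word in groups of $p$ letters. From each
group we select one jet $j_x^{m_1}Z_i$. If the jets selected so far do
not span $E_{m_1}^1(x)$, choose $\zeta$ with $\|\zeta\|_1=1$ that
annihilates them. Transport it to the starting point of the next group
and apply the preceding estimate. With probability
$1-O(\lambda^{-\kappa})$, each new jet has distance
$\gtrsim\lambda^{-A'\kappa}$ from the span of the earlier ones. We
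obtain a bounded basis of $E_{m_1}^1(x)$ with determinant
$\gtrsim\lambda^{-DA'\kappa}$. Take $A=DA'$.
\end{proof}

For $t\in\{\sigma,\tau\}$, a \emph{$t$-cell} is a product of $q$ dyadic
intervals of length $2^{-t}$. It is \emph{good at $\bar x$} if all its
intervals are regular and it contains a word satisfying \eqref{eq:span}
at $\bar x$. The cell of a random word is good with probability
$1-O(\lambda^{-\kappa})$.

We use good cells in the following way. Let $m\le m_1$. Suppose a block
of $q$ letters inside a longer word lies in a cell that is good at
$\Phi_{\bar w}(x)$. Suppose also that the part of the word before this
block has an $(m+1)$-jet at $x$ within $O(2^{-\tau})$ of that of
$\Phi_{\bar w}$. The jets $j_x^mZ_i$ of the block then lie in
$E_m^1(x)$, within $O(2^{-\tau})$ of the pullback of a family
satisfying \eqref{eq:span}. By \eqref{eq:kappa}, $2^{-\tau}$ is much
smaller than $\lambda^{-A\kappa}$. Hence every fixed $W\in\g$ can be
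written
\begin{equation}\label{eq:expand}
 j_x^mW=\sum_{i\text{ in the block}}c_i\,j_x^mZ_i,
 \qquad|c_i|\lesssim\lambda^{A\kappa}.
\end{equation}

\section{Proof of Theorem~\ref{thm:smooth}}

Given a partition $\mathcal P$ of the words of some length, a
\emph{$\mathcal P$-pair} $(w,\tilde w)$ consists of a random word $w$
and a conditionally independent sample $\tilde w$ from the atom
containing $w$.

\subsection{Branching at every multiple of one scale}

\begin{proposition}\label{prop:branch}
For $1\le N\le N_0$ there is a length $\ell_N$, depending only on
$d,\beta,p$, with the following property. For each $x$ near $x_0$ there
is a partition $\mathcal P_x^N$ of the words of length $\ell_N$ such
that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item On each atom, $j_x^{m_N}\Phi_w$ varies by $O(2^{-N\tau})$.
\item Let $c>0$ be fixed, and let $\zeta$ be a functional on $m_N$-jets
at $x$ with $|\zeta|\le1/c$ and $\|\zeta\|_N\ge c$. Then a
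$\mathcal P_x^N$-pair satisfies
\[
 \PP\bigl(|\langle\zeta,P_{w,\tilde w}\rangle|
 <\lambda^{-A_N\kappa}2^{-N\tau}\bigr)\lesssim_c\lambda^{-\kappa}.
\]
\end{enumerate}
\end{proposition}

By Taylor's theorem, (a) implies that for two words in one atom
\begin{equation}\label{eq:taylor}
 \|\Phi_{\tilde w}-\Phi_w\|_{C^{m_N-N}(B(x,C2^{-\tau}))}
 \lesssim_C2^{-N\tau}.
\end{equation}
Here $m_N-N\ge k+4$, and $m_N-N\ge m_{N+1}+4$ if $N<N_0$.

\begin{proof}
For $N=1$, take $\ell_1=q$ and partition into $\tau$-cells. Then (a) is
clear. On a good cell, \eqref{eq:deriv} and \eqref{eq:span} give an
index $i$ such that
\[
 |\partial_{\tilde y_i}\langle\zeta,P_{w,\tilde w}\rangle|
 \gtrsim\lambda^{-A\kappa}
\]
throughout the cell. Fix all the other variables. The event in (b)
confines $\tilde y_i$ to an interval of relative length
$O(\lambda^{-20\kappa/\beta})$. By \eqref{eq:regular}, this has
probability $O(\lambda^{-8\kappa})$, which proves (b).

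Now assume the proposition for some $N<N_0$. Write $r=N\tau$ and
$m=m_{N+1}$. Choose an even integer $M$ with $\kappa M/2\ge D+2$. We
use words
\[
 (u,b)=(u_1,b_1,u_2,b_2,\dots,u_M,b_M,u_{M+1}),
\]
where each $u_j$ has length $q$ and each $b_j$ has length $\ell_N$.

\smallskip\noindent\emph{Step 1: the partition.}
We define coarse data $\mathcal C$ by reading the word from the left.
For a block $u_j$, record its $\tau$-cell. For a block $b_j$, record
its atom in $\mathcal P_{x_j}^N$. Here $x_j$ is the image of $x$ under
the \emph{reference word} $\bar w_j$, which is made of fixed
representatives of all the earlier cells and atoms. Given $\mathcal C$,
all the blocks $b_j$ and all the letters of $u$ are independent.

By \eqref{eq:taylor}, every trajectory compatible with $\mathcal C$
stays within $O(2^{-\tau})$ of the reference trajectory. The same is
true of its jets of order $m+3$.

Define $\mathcal P_x^{N+1}$ by recording $\mathcal C$, the whole of
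$u$, and the dyadic cube of side $2^{-r-\tau}$ that contains
$j_x^m\Phi_{(u,b)}$. Then (a) holds.

\smallskip\noindent\emph{Step 2: linearization.}
Let $\tilde b$ be an independent copy of $b$ given $\mathcal C$, and
keep the same $u$. Write
\[
 P(u)=P_{(u,b),(u,\tilde b)},\qquad
 \Delta_j(u)=\Psi_j^*P_{b_j,\tilde b_j},
\]
where $\Psi_j$ is the map of the part of $(u,b)$ before $b_j$.
Interpolate linearly between the maps $\Phi_{b_j}$ and
$\Phi_{\tilde b_j}$, and apply Taylor's formula in the interpolation
parameter. By \eqref{eq:taylor},
\[
 j_x^mP(u)=\sum_jj_x^m\Delta_j(u)+O(2^{-2r}),
\]
and this expansion may be differentiated once in $u$. For a letter
$y_i$ of the block $u_j$, \eqref{eq:deriv} therefore gives
\begin{equation}\label{eq:key}
 \partial_{y_i}\,j_x^mP(u)
 =j_x^m\Bigl[Z_i,\sum_{l\ge j}\Delta_l\Bigr]+O(2^{-2r}).
\end{equation}
The bracket has size $O(2^{-r})$, and varies by $O(2^{-r-\tau})$ as $u$
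ranges over its cells. In particular, $j_x^mP(u)$ itself varies by only
$O(2^{-r-\tau})$.

\smallskip\noindent\emph{Step 3: almost all pairs are sensitive to some
free letter.}
Fix $\zeta$ as in (b) for $N+1$. Since $\g_{N+1}=[\g,\g_N]$ and the jet
spaces have constant dimension, some $W$ in a fixed finite subset of
$\g$ satisfies
\[
 \|\zeta'\|_N\gtrsim_c1,\qquad\zeta'=\zeta\circ\ad W .
\]
Call $(\mathcal C,b,\tilde b)$ \emph{favorable} if, for some even $j$,
the cells of $u_j$ and $u_{j+1}$ are good at their reference starting
points and
\[
 |\langle\zeta',\Phi_{\bar w_j}^*P_{b_j,\tilde b_j}\rangle|
 \ge\lambda^{-A_N\kappa}2^{-r}.
\]
The functional $\zeta'\circ\Phi_{\bar w_j}^*$ is determined by the data
before $b_j$, and $(b_j,\tilde b_j)$ is a $\mathcal P_{x_j}^N$-pair. So
each even $j$ fails with probability $O(\lambda^{-\kappa})$,
conditionally on all the data before $u_j$. Hence
\begin{equation}\label{eq:unfav}
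 \PP(\text{not favorable})\lesssim\lambda^{-\kappa M/2}
 \le\lambda^{-D-2}.
\end{equation}

Suppose the data are favorable, with index $j$, and let $\bar u$ be the
representative of the cells of $u$. Replacing the reference word by
$\Psi_j$ costs $O(2^{-r-\tau})$. Thus, at $\bar u$,
\[
 \Bigl|\Bigl\langle\zeta,\Bigl[W,\sum_{l\ge j}\Delta_l\Bigr]
 -\Bigl[W,\sum_{l\ge j+1}\Delta_l\Bigr]\Bigr\rangle\Bigr|
 =|\langle\zeta',\Delta_j\rangle|
 \gtrsim\lambda^{-A_N\kappa}2^{-r}.
\]
Using \eqref{eq:expand} for $(m+1)$-jets, expand $W$ over the block
$u_j$ in the first bracket and over $u_{j+1}$ in the second. By
\eqref{eq:key}, some letter $y_i$ of these two blocks satisfies
\[
 |\partial_{y_i}\langle\zeta,P(u)\rangle|
 \gtrsim\lambda^{-(A_N+A)\kappa}2^{-r}
\]
for all $u$ in the cells. The errors $O(2^{-r-\tau})$ are negligible
here, by \eqref{eq:kappa}. Let $\mathcal E$ be the event
\[
 |\langle\zeta,P(u)\rangle|<\lambda^{-A_{N+1}\kappa}2^{-r-\tau}.
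\]
As in the case $N=1$, regularity of the interval containing $y_i$ gives
\begin{equation}\label{eq:fav}
 \PP(\mathcal E\mid\mathcal C,b,\tilde b)\lesssim\lambda^{-8\kappa}
 \qquad\text{for favorable data}.
\end{equation}

\smallskip\noindent\emph{Step 4: conditioning on a collision.}
Let $\pi=\pi(\mathcal C,u,b)$ be the conditional probability that
$(u,\tilde b)$ has its jet in the same cube as $(u,b)$. The law of a
$\mathcal P_x^{N+1}$-pair is the law used above, weighted by
$\pi^{-1}\mathbf 1_{\{\text{same cube}\}}$. This weight does not change
the law of $(\mathcal C,u,b)$.

For a large constant $C_1$, let $\mathcal B$ be the event
$|j_x^mP(\bar u)|\le C_12^{-r-\tau}$, and put
$\pi^*=\PP(\mathcal B\mid\mathcal C,b)$. Neither depends on the
position of $u$ within its cells. By the last sentence of Step~2,
having the same cube implies $\mathcal B$. Conversely, $\mathcal B$
implies that the two cubes are at most $O(1)$ cubes apart. Given
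$(\mathcal C,u)$, only $O(2^{D\tau})$ cubes occur. Summing over the
cubes, we find
\[
 \E[\pi^*/\pi]\lesssim1,\qquad\E[1/\pi]\lesssim\lambda^D.
\]
By Markov's inequality, outside an event of probability
$O(\lambda^{-2\kappa})$ we have both
$\pi^{-1}\le\lambda^{2\kappa}/\pi^*$ and $\pi^{-1}\le\lambda^{D+1}$.
Use the first bound for favorable data and the second bound otherwise.
The weighted probability of $\mathcal E$ is at most
\[
 O(\lambda^{-2\kappa})
 +\lambda^{2\kappa}\,
 \E\Bigl[\frac{\mathbf 1_{\mathcal B}}{\pi^*}\,
 \mathbf 1_{\{\text{favorable}\}}\,
 \PP(\mathcal E\mid\mathcal C,b,\tilde b)\Bigr]
 +\lambda^{D+1}\,\PP(\text{not favorable}).
\]
Since $\E[\mathbf 1_{\mathcal B}/\pi^*]=1$, estimates \eqref{eq:unfav}
and \eqref{eq:fav} bound this by $O(\lambda^{-\kappa})$. This proves
(b) for $N+1$.
\end{proof}

\subsection{From branching to cancellation}

By \eqref{eq:scales}, we can choose $N\le N_0$ such that $r=N\tau$
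satisfies
\begin{equation}\label{eq:r}
 (k+\tfrac13)\sigma\le\Lambda-r\le(k+\tfrac23)\sigma .
\end{equation}
In particular, $2^{-r}\le\lambda^{-19/20}$. Put $\ell=kq+\ell_N$.

\begin{proposition}\label{prop:osc}
For every $x$ near $x_0$ there is a partition $\mathcal Q_x$ of the
words of length $\ell$ with the following properties. On each atom,
$j_x^1\Phi_w$ varies by $O(2^{-r})$. For every $\xi$ with
$\lambda/4\le|\xi|\le4\lambda$, a $\mathcal Q_x$-pair satisfies
\[
 \bigl|\E\,e\bigl(\xi\cdot P_{w,\tilde w}(x)\bigr)\bigr|
 \lesssim\lambda^{-\kappa}.
\]
\end{proposition}

\begin{proof}
Write $w=(v,b)$, where $v=(v_1,\dots,v_k)$ consists of $k$ blocks of
length $q$. Let $\bar v$ be the representative of the $\sigma$-cells of
$v$, and put $\bar x=\Phi_{\bar v}(x)$. The partition records the whole
of $v$ and the atom of $b$ in $\mathcal P_{\bar x}^N$. The first
assertion follows from \eqref{eq:taylor}.

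A pair has the form $((v,b),(v,\tilde b))$. With $P=P_{b,\tilde b}$,
its phase is exactly
\[
 \Theta(v)=\xi\cdot(\Phi_v^*P)(x).
\]
By \eqref{eq:taylor}, all derivatives of $\Theta$ of order at most
$k+1$ are $O(\lambda2^{-r})$ on the cells of $v$. If
$i_1<\dots<i_k$, then $Z_{i_l}$ does not depend on later letters, so
\eqref{eq:deriv} gives
\begin{equation}\label{eq:mixed}
 \partial_{i_1}\cdots\partial_{i_k}\Theta
 =\xi\cdot[Z_{i_1},[Z_{i_2},\dots,[Z_{i_k},\Phi_v^*P]\dots]](x).
\end{equation}

The values of $\g_{N+k}$ span $\R^d$ near $x_0$. So there are
$W_1,\dots,W_k$ in a fixed finite subset of $\g$ for which the
functional
\[
 \langle\zeta,W\rangle
 =\frac{\xi}{|\xi|}\cdot[W_1,[W_2,\dots,[W_k,W]\dots]](x)
\]
satisfies $\|\zeta\|_N\gtrsim1$. With probability
$1-O(\lambda^{-\kappa})$, all $k$ cells of $v$ are good at their
reference starting points and, by Proposition~\ref{prop:branch}(b),
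\[
 |\langle\zeta,\Phi_{\bar v}^*P\rangle|\ge\lambda^{-A_N\kappa}2^{-r}.
\]
Condition on such cells and on $b,\tilde b$. Expand $W_l$ over the
block $v_l$ by \eqref{eq:expand}, and use \eqref{eq:mixed}. We obtain
one index $i_l$ in each block such that
\[
 \omega=2^{-k\sigma}\,\partial_{i_1}\cdots\partial_{i_k}\Theta(\bar v)
 \quad\text{satisfies}\quad
 2^{\sigma/4}\le|\omega|\le2^{\sigma}.
\]
Here we used \eqref{eq:r} and \eqref{eq:kappa}.

Fix the other letters of $v$, and apply Cauchy--Schwarz once in each of
the $k$ chosen variables. This bounds $|\E\,e(\Theta)|^{2^k}$ by the
expectation of $e(\cdot)$ at the $k$-fold mixed difference of $\Theta$.
Let $\tilde y_{i_l}$ be the duplicated variables, and put
$t_l=2^\sigma(y_{i_l}-\tilde y_{i_l})$. The mixed difference equals
\[
 \omega t_1\cdots t_k+O(\lambda2^{-r-(k+1)\sigma})
 =\omega t_1\cdots t_k+O(2^{-\sigma/3}).
\]
The $t_l$ are independent and lie in $[-1,1]$. By \eqref{eq:regular}
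and \eqref{eq:kappa}, their laws satisfy the hypothesis of
Proposition~\ref{prop:B}. Hence
\[
 |\E\,e(\Theta)|^{2^k}\lesssim|\omega|^{-\eta_0}+2^{-\sigma/3}
 \lesssim\lambda^{-\eta_0\theta_1/4}.
\]
The result follows from \eqref{eq:kappa}.
\end{proof}

\subsection{The operator estimate}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Normalize $\|g\|_2=\|\chi\|_{C^{100d}}=1$, and put $g_0=\chi g$. Let
$\mathcal T=\int U_{\varphi_y}\,d\nu'(y)$. Since
$\mathcal S=\mathcal T^*\mathcal T$ is positive, the spectral theorem
and Jensen's inequality give
\begin{equation}\label{eq:power}
 \|\mathcal Tg_0\|_2^2=\langle\mathcal Sg_0,g_0\rangle
 \lesssim\|\mathcal S^\ell g_0\|_2^{1/\ell}.
\end{equation}
The operator $\mathcal S^\ell$ is the average over $y_1',\dots,y_\ell'$
of $\E\,U_{\Phi_w}$. We fix the $y_i'$ and estimate
$\E\,U_{\Phi_w}g_0$.

Put $L=\lambda^{-2/3}$. A smooth partition of unity gives
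$g_0=\sum_\gamma g_\gamma$, where the $g_\gamma$ are supported in
boundedly overlapping balls $B(x_\gamma,L)$. Since $1/L$ is a power
smaller than $\lambda$,
\begin{equation}\label{eq:pieces}
 \sum_\gamma\|g_\gamma\|_2^2\lesssim1,\qquad
 \sum_\gamma\|\nabla g_\gamma\|_2^2\lesssim\lambda^2,\qquad
 \sum_\gamma\int_{|\xi|\notin[\lambda/4,4\lambda]}
 |\widehat g_\gamma|^2\lesssim\lambda^{-1}.
\end{equation}

Let $G_{\gamma,w}$ be the average of $U_{\Phi_{\tilde w}}g_\gamma$ over
the atom of $\mathcal Q_{x_\gamma}$ containing $w$. It is supported in
$\Phi_w(B(x_\gamma,CL))$. For fixed $w$, these sets have bounded
overlap. Therefore
\begin{equation}\label{eq:overlap}
 \|\E\,U_{\Phi_w}g_0\|_2^2
 =\Bigl\|\E\sum_\gamma G_{\gamma,w}\Bigr\|_2^2
 \lesssim\sum_\gamma\E\|G_{\gamma,w}\|_2^2 .
\end{equation}

Fix $\gamma$ and an atom with representative $w_0$. Let $\mathcal A$ be
the affine approximation of $\Phi_{w_0}$ at $x_\gamma$, and put
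$z_w=P_{w_0,w}(x_\gamma)$. For $w$ in the atom and
$x\in B(x_\gamma,CL)$,
\[
 \Phi_w(x)=\mathcal A(x+z_w)+O(L^2),\qquad
 D\Phi_w(x)=D\mathcal A+O(L).
\]
Thus
\[
 \bigl\|U_{\Phi_w}g_\gamma
 -U_{\mathcal A}\bigl(g_\gamma(\cdot-z_w)\bigr)\bigr\|_2
 \lesssim L^2\|\nabla g_\gamma\|_2+L\|g_\gamma\|_2 .
\]
By \eqref{eq:pieces}, these errors contribute $O(\lambda^{-2/3})$ to
\eqref{eq:overlap}. By Plancherel's theorem, the main term for a given
$\gamma$ is
\[
 \int|\widehat g_\gamma(\xi)|^2\,
 \E\,e\bigl(\xi\cdot(z_{\tilde w}-z_w)\bigr)\,d\xi,
\]
where $(w,\tilde w)$ is a $\mathcal Q_{x_\gamma}$-pair. We have
$z_{\tilde w}-z_w=P_{w,\tilde w}(x_\gamma)+O(2^{-2r})$ and
$\lambda2^{-2r}\le\lambda^{-9/10}$. So Proposition~\ref{prop:osc} and
\eqref{eq:pieces} bound \eqref{eq:overlap} by $O(\lambda^{-\kappa})$.

Now \eqref{eq:power} gives
$\|\mathcal Tg_0\|_2\lesssim\lambda^{-\kappa/(4\ell)}$. The length
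$\ell$ is bounded in terms of $d,\beta,p$. Summing over the measures in
Lemma~\ref{lem:scales} costs a factor $\Lambda^2$, which is absorbed by
halving the exponent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
By scaling, assume $C=1$. By a partition of unity, assume that $a$ is
supported in a box $\Omega_0\times I_0$ as in
Proposition~\ref{prop:main}. Composition with $\varphi_{y_0}$ is
locally bounded on every Sobolev space, so the normalization
$\varphi_{y_0}=\mathrm{id}$ is harmless. The adjoint of $T=T_{a,\nu}$
has the form
\[
 T^*g=\int U_{\varphi_y}\bigl(\tilde a(\cdot,y)g\bigr)\,d\nu(y)
\]
with $\tilde a$ smooth. Expand $\tilde a$ in a Fourier series in $y$.
The coefficients decrease rapidly in $C^{100d}$. An exponential times
$\nu$ is a combination of four positive measures bounded by $\nu$.
Hence
$\|T^*\Pi_\lambda\|_{2\to2}\lesssim\lambda^{-\eps_0}$, where
$\Pi_\lambda$ are the Littlewood--Paley projections.

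The operator $T^*$ is an average of compositions with smooth
diffeomorphisms, so it is bounded on every $H^s$. This gives
\[
 \|\Pi_{\lambda'}T^*\Pi_\lambda\|_{2\to2}
 \lesssim_j\min\{\lambda/\lambda',\lambda'/\lambda\}^j
\]
for all $j$. Take the geometric mean of the two bounds and apply
Schur's test. We obtain $T^*:H^s\to H^{s+\eps_0/2}$ for all $s$, and
duality gives \eqref{eq:smooth}.
\end{proof}

\section{Uniform gains, dimension, and entropy}

\begin{proof}[Proof of Theorem~\ref{thm:dich}\textup{(i)}]
The gain just obtained depends only on $d$, $\beta$ and $p(m_1)$, and
$m_1$ depends only on $\beta$. We show that $p(m_1)\le D+1$ off an
analytic hypersurface.

Let $\mathcal W_j(x,y)$ be the span of the $m_1$-jets at $x$ of the
brackets of weight at most $j$ in the fields $\partial_y^aV_y$. The
generic rank of $\mathcal W_j$ is nondecreasing in $j$ and at most $D$.
So it is the same for $j$ and $j+1$ for some $1\le j\le D+1$.

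On the open set where $\mathcal W_j$ has its generic rank, it is a
vector bundle equal to $\mathcal W_{j+1}$. Its sections are preserved
by $\partial_y$ and by the Lie derivative along $V_y$. Indeed, these
operators obey the Leibniz rule and raise the weight of a generator by
one. Taking commutators, we see that the sections are also preserved by
the Lie derivative along each $\partial_y^aV_y$. Thus $\mathcal W_j$
contains the jets of all brackets, and $p(m_1)\le j$ on this open set.

By Lemma~\ref{lem:special}, some determinant of $d$ brackets, each of
length at least two, is not identically zero. Let $R$ be the product of
this determinant, a nonzero minor of $\mathcal W_j$ of maximal size,
and a power of $\det D_xF$. We take the power large enough to clear all
denominators and to make $R$ vanish where $\det D_xF$ does. Then $R$
has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
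Let $\eps=\eps(d,\beta/2)$, which we may assume is less than $1/2$.
Choose a $(\beta/2)$-Frostman probability measure $\nu$ on a compact
subset of $B$. For $d-1<\alpha<\dim A$, choose a probability measure
$\mu$ of finite $\alpha$-energy on a compact subset of $A$. Then
$\mu\in H^{(\alpha-d)/2}$.

For all $y$ outside a countable set, the zero set of $R(\cdot,y)$ has
dimension at most $d-1$. Hence $(\mu\times\nu)\{R=0\}=0$. We can
therefore choose $a\ge0$, supported in $\{R\ne0\}$, such that
\[
 \mu_1=T_{a,\nu}^*\mu=F_*\bigl(a\,(\mu\times\nu)\bigr)
\]
is nonzero. It is supported on a compact subset of $F(A\times B)$. By
Theorem~\ref{thm:dich}(i) and duality,
$\mu_1\in H^{(\alpha-d)/2+\eps}$.

If $\alpha+2\eps<d$, then $\mu_1$ has finite $(\alpha+2\eps)$-energy.
Otherwise it has an $L^2$ density. Letting $\alpha$ tend to $\dim A$
proves (i) and (ii).

For (iii), repeat the argument with $\mu_1$ in place of $\mu$, and so
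on. We obtain nonzero positive measures
$\mu_j\in H^{(\alpha-d)/2+j\eps}$ supported on compact subsets of
$A_j$. When $j\eps\ge d+1$, the measure $\mu_j$ has a continuous
density, so its support contains a ball.
\end{proof}

The next argument combines the duality between entropy inequalities and
Brascamp--Lieb inequalities \cite{CCE} with the mutual information
penalty of \cite{IPQSX}.

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
(i) Let $\nu$ be the law of $Y$, and choose $a$ equal to one near
$K\times J$. Take $\eps=\eps(d,\beta)<d/2$ and define $\varrho>2$ by
$1/\varrho=1/2-\eps/d$. Smoothing and Sobolev embedding give
\begin{equation}\label{eq:hyper}
 \iint g_1(x)\,g_2(F(x,y))\,dx\,d\nu(y)
 \lesssim C\,\|g_1\|_{\varrho'}\|g_2\|_2
\end{equation}
for nonnegative $g_1,g_2$, with $g_1$ supported near $K$.

We may assume $n$ is large. Put $Z=F(X,Y)$,
$\delta_X=dn-H_n(X)$ and $\delta_Z=dn-H_n(Z)$. Let $\rho_X$ and
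$\rho_Z$ be the densities obtained by spreading the mass of each dyadic
cell of side $2^{-n}$ uniformly over that cell. For a pair of cells
$(Q,Q')$ define
\[
 \phi(Q,Q')=\rho_X(Q)^{1/\varrho'}
 \sup_{F(Q\times Q')}\rho_Z^{1/2}.
\]
The set $F(Q\times Q')$ has diameter $O(2^{-n})$. So \eqref{eq:hyper}
shows that
\[
 \sum_{Q,Q'}2^{-dn}\nu(Q')\,\phi(Q,Q')\lesssim C .
\]
The relative entropy of the joint law of the cells of $(X,Y)$ with
respect to the weights $2^{-dn}\nu(Q')$ is
$\delta_X+\MI_n(X;Y)$. Jensen's inequality now gives
\[
 \frac{\delta_X}{\varrho'}+\frac{\delta_Z}{2}
 \le\E\log\phi\le\delta_X+\MI_n(X;Y)+O(1+\log C).
\]
This is (i), with $c=1-2/\varrho$.

(ii) Put $S=X+Y$. Apply (i) to $G$, with $d=1$ and $\beta=s_2$, and set
$\eta=c(1-s_1)/4$. The function $R(x+y,y)$ is a nonzero polynomial. By
\cite[Lemma~3.3]{IPQSX}, a bounded conditionally Frostman pair
satisfies $\PP(|R(X+Y,Y)|\le t)\lesssim t^\theta$ for some $\theta>0$.
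Hence there is a fixed finite grid in the $(S,Y)$-plane whose closed
cells lying in $\{R\ne0\}$ carry probability at least $1-\eta$.

Let $\mathcal L$ be the label of the grid cell, and let $w_j$ be the
probability of cell $j$. Conditionally on cell $j$, the law of $Y$ is
$(s_2,O(1/w_j))$-Frostman, and $H_n(S)\ge s_1n-O(1+\log(1/w_j))$.
Average (i) over the cells lying in $\{R\ne0\}$. Conditioning on
$\mathcal L$ increases mutual information by at most
$H(\mathcal L)=O(1)$, and $\sum_jw_j\log(1/w_j)=O(1)$. We obtain
\[
 H_n(f(X,Y))+2\MI_n(S;Y)\ge\bigl(s_1+c(1-s_1)-\eta\bigr)n-O(1).
\]
The conditional Frostman bound also gives
$\MI_n(S;Y)\le H_n(S)-s_1n+O(1)$. Combining the two inequalities proves
(ii), with $c'=c/4$.
\end{proof}

\section{Examples and obstructions}

\begin{proof}[Proof of Theorem~\ref{thm:dich}\textup{(ii)}]
Shrink the box in \eqref{eq:special} so that $h_2$ is either constant
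or a diffeomorphism. Choose an integer $b\ge3$ with
$\log(b-1)/\log b\ge\beta$. Let $\nu_0$ be the law of a number whose
base-$b$ digits are independent and uniform on $\{0,\dots,b-2\}$. It is
$\beta$-Frostman, and $\widehat\nu_0(b^j)=\widehat\nu_0(1)\ne0$ for all
$j\ge0$.

If $h_2$ is a diffeomorphism, choose $\nu$ so that $(h_2)_*\nu$ is an
affine copy of $\nu_0$. If $h_2$ is constant, take any
$\beta$-Frostman probability measure compactly supported in the
interval. In both cases
\[
 \Bigl|\int e(\lambda_jh_2)\,d\nu\Bigr|\gtrsim1
\]
along a sequence $\lambda_j\to\infty$.

Take $a=a_1(x)a_2(y)$, with $a_1\not\equiv0$ and $a_2=1$ on
$\operatorname{supp}\nu$. Take $g_j=\chi\,e(\lambda_jh)$, with $\chi=1$
on $F(\operatorname{supp}a)$. Then $\|g_j\|_2$ is bounded, while
\[
 T_{a,\nu}g_j=a_1\,e(\lambda_jh_1)\int e(\lambda_jh_2)\,d\nu
\]
has $H^\eps$ norm $\gtrsim\lambda_j^\eps$.
\end{proof}

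The derived algebra cannot be replaced by $\g$ in the definition of a
nondegenerate point. For the translations
\[
 F(x,y)=x+(y,y^2,\dots,y^d),
\]
the algebra $\g$ spans $\R^d$, and averages against smooth measures are
smoothing. But this map is special.

A small noncommutative term removes the obstruction. On
$\R^2=\mathbb C$, consider
\[
 F(z,y)=(1+iy)z+y^2 .
\]
At $y_0=0$ we have $V^{(0)}=iz$ and $V^{(1)}=z+2$. Their bracket is the
constant field $-2i$, and its bracket with $V^{(0)}$ is the constant
field $-2$. Every point $(z,0)$ is therefore nondegenerate. By
Theorem~\ref{thm:sets}, for every Borel set $B\subset\R$ of positive
dimension and every planar Borel set $A$ of dimension sufficiently
close to two, the union $\bigcup_{y\in B}\bigl((1+iy)A+y^2\bigr)$ has
positive area.

\begin{thebibliography}{99}

\bibitem{BZ} M. Bays and T. Zou, An asymmetric version of
Elekes--Szab\'o via group actions, preprint, 2024.

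\bibitem{B} J. Bourgain, The discretized sum-product and projection
theorems, \emph{J. Anal. Math.} 112 (2010), 193--236.

\bibitem{BD} J. Bourgain and S. Dyatlov, Fourier dimension and spectral
gaps for hyperbolic surfaces, \emph{Geom. Funct. Anal.} 27 (2017),
744--771.

\bibitem{BG} J. Bourgain and A. Gamburd, On the spectral gap for
finitely-generated subgroups of $\mathrm{SU}(2)$, \emph{Invent. Math.}
171 (2008), 83--121.

\bibitem{BISG} R. Boutonnet, A. Ioana and A. Salehi Golsefidy, Local
spectral gap in simple Lie groups and applications, arXiv:1503.06473.

\bibitem{CCE} E. Carlen and D. Cordero-Erausquin, Subadditivity of the
entropy and its relation to Brascamp--Lieb type inequalities,
\emph{Geom. Funct. Anal.} 19 (2009), 373--405.

\bibitem{CPS} D. Cheong, T. Pham and C.-Y. Shen, Packing sets by rigid
motions and similarities, arXiv:2611.15402.

\bibitem{CNSW} M. Christ, A. Nagel, E. M. Stein and S. Wainger,
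Singular and maximal Radon transforms: analysis and geometry,
\emph{Ann. of Math.} 150 (1999), 489--577.

\bibitem{DO} C. Demeter and W. O'Regan, New discretised polynomial
expander and incidence estimates, arXiv:2601.01264.

\bibitem{ER} G. Elekes and L. R\'onyai, A combinatorial problem on
polynomials and rational functions, \emph{J. Combin. Theory Ser. A} 89
(2000), 1--20.

\bibitem{HS} W. He and N. de Saxc\'e, Sum-product for real Lie groups,
arXiv:1806.06375.

\bibitem{IPQSX} A. Iosevich, T. Pham, N. D. Quan, S. Senger and B. Xue,
Entropy expansion for general polynomial images of Frostman random
variables, preprint.

\bibitem{LPPS} J. Li, M.-Q. Pham, T. Pham and C.-Y. Shen, Explicit
dimension expansion for analytic maps and spectral averaging for Jacobi
operators with singular site laws, arXiv:2611.41745.

\bibitem{OSS} T. Orponen, N. de Saxc\'e and P. Shmerkin, On the Fourier
decay of multiplicative convolutions, arXiv:2309.03068.

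\bibitem{Pham} M.-Q. Pham, On Hausdorff dimensions of $k$-point
configuration sets and Elekes--R\'onyai type theorems,
arXiv:2603.03567.

\bibitem{RZ} O. Raz and J. Zahl, On the dimension of exceptional
parameters for nonlinear projections, and the discretized
Elekes--R\'onyai theorem, \emph{Geom. Funct. Anal.} 34 (2024),
209--262.

\bibitem{dS} N. de Saxc\'e, Borelian subgroups of simple Lie groups,
arXiv:1408.1579.

\end{thebibliography}

\end{document}
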